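# Lattice W-algebras and the Toda conjecture for all orbifold projective lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every orbifold projective line we construct an explicit bihamiltonian lattice hierarchy from the $q$-characters of the associated star-shaped Kac–Moody algebra. We prove that, after a Miura transformation defined over the Novikov ring, this hierarchy governs the descendant Gromov–Witten theory of the orbifold in all genera. There is no restriction on the number of orbifold points or on the Euler characteristic.

## 1. Introduction

Marshall [18] derived the Poisson pencils of the extended bigraded Toda hierarchies from the lattice W-algebra of type $A$. He adjoined one field and tuned the bracket until it became linear in one coordinate. He asked for an extension to other root systems, and expected applications to Frobenius manifolds such as those of [9].

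The bigraded Toda hierarchies govern the Gromov–Witten theory of projective lines with at most two orbifold points. We solve the corresponding problem for the line $\mathbb P^1_a$ with arbitrary orbifold points of orders $a_1,\dots,a_n\ge2$. Put $\chi=2-\sum_s(1-1/a_s)$. The best previous results known to me are the following.

* For $n=0$ the answer is the Toda conjecture, now a theorem [14, 23, 11]. For $n\le2$ it is the extended bigraded Toda hierarchy [2, 21, 3].
* For $\chi>0$ (types ADE), Milanov, Shen and Tseng [20] found Hirota equations, without the flows of the descendants of the unit. Cheng and Milanov [4] obtained the full hierarchy in type $D$.
* For $a=(3,3,3),(2,4,4),(2,3,6)$, Milanov [19] recently found Hirota equations, again without those flows.

I know of no explicit description for $a=(2,2,2,2)$ or for any $a$ with $\chi<0$. The general theory [10, 1, 17] attaches a *Dubrovin–Zhang (DZ) hierarchy* to every $\mathbb P^1_a$, but it takes Gromov–Witten invariants as input. Our construction uses only a graph, and it produces all the flows and both Poisson brackets.

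### 1.1. The construction

Let $I$ be the vertex set of the star with centre $0$ and arms $(s,1)-(s,2)-\dots-(s,a_s-1)-0$. Put $L=I\setminus\{0\}$. Take fields $Y_i=e^{y_i}$ $(i\in I)$ and $Q=e^u$ depending on $x$, and write $y_*=u$. Set
$$q=e^{\epsilon\partial_x/2},\qquad f^{[r]}=q^rf,\qquad \Delta=q-q^{-1},$$
$$M_i=Q^{\delta_{i0}}\prod_{j\sim i}Y_j,\qquad z_i=\frac{M_i}{Y_i^{[-1]}Y_i^{[1]}},\qquad X_i=Y_i\,(1+z_i^{[1]}).$$
Give $Q$ weight $\chi$, and give $Y_i$ weight $d_i$, where $d_{(s,j)}=j/a_s$ and $d_0=1$. Put $d_*=0$. Each $z_i$ has weight $0$.

Define a symmetric matrix $C(q)$, indexed by $I\cup\{*\}$, by $(Cy)_i=\log z_i$ and $(Cy)_*=y_0$. It is minus the quantum Cartan matrix, bordered by one row and column. Its determinant at $q=1$ is $\pm\prod a_s\neq0$. We give the fields $y$ the constant Poisson operator
$$B=\epsilon^{-1}\Delta\,C^{-1}.$$

On the arm $s$ put $Y_{s,0}=1$, $Y_{s,a_s}=Y_0$ and $\Lambda_k=Y_{s,k}^{[k-1]}/Y_{s,k-1}^{[k]}$. Define $U_{s,j}$ by
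$$(1+\Lambda_{a_s}q^2)\cdots(1+\Lambda_1q^2)=1+\sum_{j=1}^{a_s}U_{s,j}^{[j-1]}q^{2j}.\tag{1}$$
Then $U_{s,a_s}=Y_0=:U_0$ for all $s$. Thus $U=(U_i)_{i\in I}$ describes $n$ difference operators, as in [18], glued along their last coefficient. Let $\Pi$ be the operator $B$ written in the variables $(U,u)$.

Let $T_i$ be the fundamental $q$-character at the vertex $i$. It is defined in Proposition 1 and computed by the recursion (8). It has the form $T_i=U_i+R_i(U,Q)$, where $R_i=O(Q)$ has poles only in shifts of $U_0$.

Now take new fields $v=(v_i)_{i\in I}$. Let $\mathbf e$ be the unit vector, or vector field, in the direction of $v_0$. The key equation is
$$U(\lambda)=v-\lambda\mathbf e-\big[R(U(\lambda),Q)\big]_-,\tag{2}$$
where $[\ ]_-$ keeps the negative powers in the expansion at $\lambda=\infty$. Iteration in $Q$ gives a unique solution
$$U(\lambda)=v-\lambda\mathbf e+w\lambda^{-1}+O(\lambda^{-2}).$$

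Factor (1) at $U=U(\lambda)$ with $\Lambda_k=-\omega^{k-1}\zeta\,(1+O(\zeta^{-1}))$, where $\zeta=\lambda^{1/a_s}$ and $\omega=e^{2\pi i/a_s}$. The leading terms are distinct, so the formal inverse function theorem gives a unique factorization. Write $y_i(\lambda)=d_i\log\lambda+\text{const}+\tilde y_i$ with $\tilde y_i=o(1)$, and put $\tilde y_*=u$. Define $h_{0,m}$, $h_{s,m}$, $h_{*,m}$, for rational $m>0$, as the coefficients of $\lambda^{-m}$ in
$$\int\tilde y_0\,dx,\qquad\int\tilde y_{s,1}\,dx,\qquad\frac12\int\tilde y\cdot\frac{\epsilon\partial_x}{\Delta}\,C\tilde y\,dx.\tag{3}$$

### 1.2. Results

Write $\mathcal L$ for the Lie derivative, and regard $w$ as an evolutionary vector field with zero $u$-component.

**Theorem A.** *For every $a$, the operators*
$$P_1=\mathcal L_{\mathbf e}\Pi(v),\qquad P_2=\Pi(v)-\mathcal L_wP_1$$
*are compatible Poisson operators in the fields $(v,u)$. The functionals $h_{\bullet,m}$ commute for both brackets, and $P_1\,\delta h_{\bullet,m+1}=P_2\,\delta h_{\bullet,m}$. If $\chi>0$, all these objects are polynomial in $Q$.*

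A *Miura transformation* is a change of variables whose $\epsilon^k$ term is a differential polynomial of degree $k$. Let $\mathcal F=\sum_g\epsilon^{2g-2}\mathcal F_g$ be the descendant potential of $\mathbb P^1_a$, with times $t^{\alpha,p}$. Let $x$ be the primary time of the unit and $\eta$ the Poincaré pairing. A Novikov variable $\mathsf Q$ is included by writing $Q=\mathsf Qe^u$.

**Theorem B.** *Let $n\ge3$.*

1. *At $\epsilon=0$, $(P_1,P_2)$ is the flat pencil of the quantum cohomology of $\mathbb P^1_a$. The genus zero potential $F$ converges near the large radius limit, and $\partial_u^2F=\partial_uw_0|_{\epsilon=0}$.*
2. *The pencil is generically semisimple, and all its central invariants equal $1/24$.*
3. *There is a Miura transformation $\mu$ with coefficients in $\mathbb C[v][[Q]]$ that carries $(P_1,P_2)$ to the DZ pencil. It carries a basis $D_{\alpha,p}$ of the span of the flows $P_1\delta h_{\bullet,m}$ to the DZ flows. It carries the solution with initial data $v_0=x$, $v_i=0$ $(i\in L)$, $u=0$ to*
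$$\hat t^\alpha=\epsilon^2\eta^{\alpha\beta}\frac{\partial^2\mathcal F}{\partial x\,\partial t^{\beta,0}}.\tag{4}$$

For $\chi>0$ the Frobenius manifolds in part 1 are those of the extended affine Weyl groups [9, 24]. So Theorem B includes the extension of Marshall's picture to types $D$ and $E$. The transformation $\mu$ is determined recursively in §7. We do not give a closed formula for it, nor Hirota equations.

**Example.** Let all $a_s=2$, and write $v_s=v_{s,1}$. The Hamiltonian $H=-h_{0,2}=\int(\frac12v_0^2+w_0)\,dx$ has density
$$\frac{v_0^2}2+Q\prod_sv_s+Q^{[-1]}Q^{[1]}\sum_{k=0}^{n-2}\big(v_0^{[2]}-v_0\big)^k\,e_{n-2-k}+O(Q^3),$$
where $e_l$ is the $l$th elementary symmetric function of the $v_s^{[-1]}v_s^{[1]}$. Its flow is
$$\epsilon\dot u=\Delta\frac{\delta H}{\delta v_0},\qquad\epsilon\dot v_0=\Delta\frac{\delta H}{\delta u},\qquad\epsilon\dot v_s=(q^2-q^{-2})\frac{\delta H}{\delta v_s}.$$
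For $n=0$ this is the Toda lattice. For $n=3$ the only further term in the density is $Q^{[-2]}Q^2Q^{[2]}$.

**Sources.** The $q$-characters and their brackets are due to Frenkel and Reshetikhin [13]. Proposition 1 adapts arguments of Frenkel–Mukhin [12] and Hernandez [16]. Couplings like $Q$, and polynomiality conditions on $q$-characters, appear in gauge theory in [22]. Section 5.2 follows Dubrovin [5]. The main new ingredient is equation (2). It replaces linearity in one generator, which follows from a weight count only when $\chi>0$.

## 2. The lattice W-algebra

In this section all shifts are independent variables. Let $\mathcal Y$ be the ring of series $\sum_{d\ge0}f_d$, where $f_d$ is a Laurent polynomial in the $Y_i^{[r]}$ and a homogeneous polynomial of degree $d$ in the $Q^{[r]}$. Let $\mathcal K_j\subset\mathcal Y$ be the subring defined in the same way using polynomials in the shifts of $X_j$ and of $Y_k^{\pm1}$, $k\ne j$. Put $\mathcal W=\bigcap_j\mathcal K_j$.

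A monomial is *$J$-dominant* if it contains no negative power of any $Y_j^{[r]}$ with $j\in J$. It is *dominant* if it is $I$-dominant. The $z_j^{[r]}$ are multiplicatively independent, because the quantum Cartan matrix has nonzero determinant.

For a $J$-dominant monomial $m$, define $\mathcal E_J(m)$ by replacing each $Y_j$, $j\in J$, as follows:

* by $X_j$, if $J$ is one vertex or two nonadjacent vertices;
* by $Y_j(1+z_j^{[1]}+z_j^{[1]}z_k^{[2]})$, if $J=\{j,k\}$ is an edge;
* by $U_j$, if $J=L$.

In each case $\mathcal E_J(m)\in\bigcap_{j\in J}\mathcal K_j$, and $\mathcal E_J(m)/m$ is a polynomial with constant term $1$ in the shifts of the $z_j$, $j\in J$. The first two cases follow by inspection. For the third, use the following identities on an arm:
$$\Lambda_{k+1}=\Lambda_kz_k^{[k]},\qquad\Lambda_k+\Lambda_{k+1}=X_k^{[k-1]}/Y_{k-1}^{[k]},\qquad\Lambda_{k+1}\Lambda_k^{[2]}=Y_{k+1}^{[k]}/Y_{k-1}^{[k+2]}.$$

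Order monomials so that multiplication by any $z_k^{[r]}$ lowers them. Every element of $\mathcal K_j$ is a series in the $\mathcal E_j(m)$. Hence *its maximal monomials are $j$-dominant*.

**Proposition 1.**

(a) *There is a unique $T_i\in\mathcal W$ of the form $Y_iG(z)$, with $G$ a power series and $G(0)=1$, whose only dominant monomial is $Y_i$.*

(b) *$T_i=U_i+R_i$, where $R_i=O(Q)$ has coefficients polynomial in the shifts of $U$ and $U_0^{-1}$. Moreover*
$$R_0=Q^{[1]}\prod_sU_{s,a_s-1}^{[1]}\Big/U_0^{[2]}+O(Q^2).\tag{5}$$

(c) *Every element of $\mathcal W$ is a series in the $Q^{[r]}$ with coefficients polynomial in the $T_i^{[r]}$.*

*Proof.* The *depth* of a monomial $Y_i\prod z$ is its degree in $z$. Call a monomial of depth $h$ *admissible* if each factor $z_j^{[r]}$ has $1\le r\le h$ and $r\equiv1+\operatorname{dist}(i,j)\pmod 2$. If $m$ is admissible and $j$-dominant, all monomials of $\mathcal E_j(m)$ are admissible.

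We construct $T_i$ depth by depth. Suppose $f=Y_i+\cdots$ has been constructed up to depth $h$. Suppose also that, for each $j$, it agrees to that depth with a combination $f_j$ of the $\mathcal E_j(m)$, with $m$ admissible of depth at most $h$. Give a monomial $m'$ of depth $h+1$ coefficient zero if it is dominant. If it is not $j$-dominant, give it its coefficient in $f_j$.

We must check that two such indices $j,k$ give the same answer. Subtract from $f$, depth by depth, multiples of the $\mathcal E_{\{j,k\}}(m)$. This is possible up to depth $h$, because the monomials of least depth in each remainder are $\{j,k\}$-dominant. So $f$ agrees up to depth $h$ with some $f_{jk}\in\mathcal K_j\cap\mathcal K_k$. The element $f_{jk}-f_j\in\mathcal K_j$ has no terms of depth at most $h$, so $m'$ does not occur in it. The same holds for $k$. This completes the induction.

The same subtraction writes $T_i$ as a series in the $\mathcal E_L(m)$. Give $Y_{s,j}$ *height* $j(a_s-j)$, and give $Y_0$ and $Q$ height $0$. Each $z_j$ with $j\in L$ has height $-2$. An $L$-dominant $m$ has nonnegative height, and the monomials of $\mathcal E_L(m)$ have height at least $-\operatorname{ht}(m)$. Therefore every monomial of $T_i$ of depth $h$ and $Q$-degree $d$ satisfies
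$$h\le c_0(d+1)\tag{6}$$
for a constant $c_0$. Thus $T_i\in\mathcal Y$, and so $T_i\in\mathcal W$. Uniqueness holds because the maximal monomials of a difference would be dominant.

Fundamental weights of type $A$ are minuscule. So $Y_i$ is the only $L$-dominant monomial of $Q$-degree $0$ in $T_i$, and $Y_0z_0^{[1]}$ is the only one of $Q$-degree $1$ in $T_0$. This proves (b).

For (c), let $f_d$ be the term of lowest $Q$-degree in $f\in\mathcal W$. It lies in $\mathcal K_j$ for $j\in L$, and it has no negative powers of $Y_0$ because $f\in\mathcal K_0$. Its monomials of greatest height are therefore dominant. Subtracting their $\mathcal E_L$ and repeating, we write $f_d$ as a polynomial in the shifts of $U$ and $Q$. Subtract from $f$ the same polynomial in $T$ and $Q$, and continue. ∎

Write $f'$ for the Fréchet derivative in $y$, and put $\{f,g\}=f'Bg'^\dagger$.

**Proposition 2.** *In the variables $(T,u)$, the operator $B$ becomes an operator $\Theta(T,Q)$ that is polynomial in the shifts of $T$ at each order in $Q$. We have $\Pi=\Theta|_{Q=0}$, and $\Pi$ has degree at most one in the shifts of $U_0$.*

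*Proof.* Let $f=Y_\alpha G(z)$ and $g=Y_\beta\tilde G(z)$, where $Y_*=Q$. Then $f'=f\mathbf e_\alpha+ZC$, where $\mathbf e_\alpha$ is a coordinate row vector and
$$Z_k=\sum_rz_k^{[r]}\frac{\partial f}{\partial z_k^{[r]}}\,q^r,\qquad Z_*=0.$$
Define $\tilde Z$ in the same way from $g$. Since $CB=BC=\Delta/\epsilon$,
$$\{f,g\}=fB_{\alpha\beta}\,g+\epsilon^{-1}N(f,g),\qquad N(f,g)=Z_\beta\Delta g+f\Delta\tilde Z_\alpha^\dagger+Z\Delta C\tilde Z^\dagger.$$
At each order in $Q$, $N(f,g)$ is a finite difference operator. On the generators of $\mathcal K_k$ it vanishes, except for
$$N(X_k,X_k)=qM_kq-q^{-1}M_kq^{-1}.$$

Temporarily expand $B$ as a Laurent series in $q$. By the Leibniz rule, the coefficients of $\{f,g\}$ lie in $\mathcal K_k$ whenever $f,g\in\mathcal K_k$. Hence the coefficients of $N(T_i,T_j)$ lie in $\mathcal W$, and Proposition 1(c) applies. The remaining entries are $\{T_i,u\}=T_iB_{i*}$ and $\{u,u\}=B_{**}$. Reduction modulo $Q$ gives $\Pi$.

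The entry $\Pi_{\alpha\beta}$ has weight $d_\alpha+d_\beta$, so only $\Pi_{00}$ could be quadratic in $U_0$. But $(Cy)_*=y_0$ gives $B_{0\beta}=\delta_{\beta*}\Delta/\epsilon$, so $\Pi_{00}=0$. ∎

The $L\times L$ block of $C^{-1}$ is block diagonal, with one block for each arm. The formulas above therefore show that $P_1$ has one block for each arm, together with the entries $(P_1)_{0*}=(P_1)_{*0}=\Delta/\epsilon$. It involves neither $v_0$ nor $Q$.

## 3. Proof of Theorem A

We work with series in $Q$ and $\epsilon$ whose coefficients are Laurent series in $\lambda^{-1}$. By (2),
$$T(\lambda):=T(U(\lambda),Q)=v-\lambda\mathbf e+\big[R(U(\lambda),Q)\big]_+$$
is polynomial in $\lambda$ at each order in $Q$.

Let $J$ and $\tilde J$ be the Fréchet derivatives of $(U(\lambda),u)$ and $(T(\lambda),u)$ with respect to $(v,u)$. Both equal $1+O(Q)$. By Proposition 2 and the chain rule,
$$P(\lambda):=J^{-1}\,\Pi(U(\lambda))\,(J^{-1})^\dagger=\tilde J^{-1}\,\Theta(T(\lambda),Q)\,(\tilde J^{-1})^\dagger.\tag{7}$$
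This operator is Poisson, since it is $B$ in other coordinates.

The second expression in (7) is polynomial in $\lambda$ at each order in $Q$. The first is $O(\lambda)$, because $J=1+O(\lambda^{-1})$ and $\Pi$ is at most linear in $U_0$. **So $P(\lambda)$ is linear in $\lambda$.** Expanding the first expression gives
$$P(\lambda)=-\lambda P_1+\Pi(v)-w(P_1)+w'P_1+P_1w'^\dagger=P_2-\lambda P_1.$$
This proves compatibility.

The first two functionals in (3) are Casimirs of $B$, and the third generates $\partial_x$. The same is therefore true for $P(\lambda)$. Comparing powers of $\lambda$ gives $P_1\delta h_{\bullet,m+1}=P_2\delta h_{\bullet,m}$. It also shows that $P_1\delta h_{\bullet,m}=0$ for $m\le1$, except that $P_1\delta h_{*,1}=-\partial_x$.

For any two of the families $h,\tilde h$ we get
$$\{h_{m+1},\tilde h_{m'}\}_1=\{h_m,\tilde h_{m'}\}_2=\{h_m,\tilde h_{m'+1}\}_1.$$
Lowering $m$ until $m\le1$ shows that all these brackets vanish.

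Each coefficient of $U(\lambda)$ is weighted homogeneous. If $\chi>0$, all weights are positive, so these coefficients are polynomials. ∎

Uniqueness in (2) also gives $U(\lambda;v+c\mathbf e)=U(\lambda-c;v)$. Consequently $[\mathbf e,w]=0$ and $\mathcal L_{\mathbf e}P_2=P_1$. For $\bullet\ne*$ we also get $\mathbf e(h_{\bullet,m+1})=m\,h_{\bullet,m}$.

## 4. Convergence

**Proposition 3.** *The coefficients of $U(\lambda)$, and hence those of $P_2$ and of the $h_{\bullet,m}$, converge on one polydisc around $(v,Q)=0$, at every order in $\epsilon$.*

*Proof.* **Step 1: a recursion for $T_i=Y_iG$.** Let $G_r$ be $G$ with all $z_k^{[l]}$, $l>r$, set to zero. Thus $G_0=1$. Let $j$ satisfy $r\equiv1+\operatorname{dist}(i,j)\pmod 2$.

Consider an admissible $j$-dominant monomial with no factor $z_k^{[l]}$, $l>r$. It cannot contain $z_j^{[r]}$, since nothing could cancel $1/Y_j^{[r+1]}$. Hence $Y_iG_r$ depends on $Y_j$ only through the $X_j^{[l]}$ with $l\le r-1$. Setting $z_j^{[r]}=0$ just replaces $X_j^{[r-1]}$ by $Y_j^{[r-1]}$.

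This replacement is undone by the substitution $Y_j^{[l]}\mapsto\rho_{j,l}Y_j^{[l]}$, where
$$\rho_{j,r-1}=1+z_j^{[r]},\qquad\rho_{j,l}=1+z_j^{[l+1]}\big(1-\rho_{j,l+2}^{-1}\big).$$
The vertices $j$ of the given parity are pairwise nonadjacent, so we may do this for all of them. Set $\rho=1$ at the other vertices. Then
$$G_r(z)=\rho_{i,0}\,G_{r-1}(\bar z),\qquad\bar z_k^{[l]}=z_k^{[l]}\,\frac{\prod_{j\sim k}\rho_{j,l}}{\rho_{k,l-1}\,\rho_{k,l+1}}.\tag{8}$$

**Step 2: bounds.** If all $|z|\le1/8$, then $|\rho_{j,l}-1|\le2^{l-r-2}$ by descending induction on $l$. So $|\bar z_k^{[l]}|\le|z_k^{[l]}|\exp(c\,2^{l-r})$ with $c=n+2$. Iterating (8) gives $|G_r|\le2$ on the polydisc of radius $\delta=e^{-c}/8$, for every $r$.

The part $G_{h,d}$ of $G$ of depth $h$ and $Q$-degree $d$ obeys the same bound, and it involves only shifts $l\le h$. Suppose that $|z_j|\le A$ for $j\in L$, where $A\geq\delta$. To estimate the coefficient of $\epsilon^k$, take the $\log z_j(x)$ to be polynomials of degree $k$ whose nonconstant coefficients are bounded.

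For complex $|\epsilon|\le\text{const}/h$, all the relevant shifts satisfy $|z_j^{[l]}|\le2|z_j|$ at $x=0$. By Cauchy's inequality, the $\epsilon^k$ coefficient of $G_{h,d}$ is at most
$$C_k\,h^k\,(2A/\delta)^{h-d}\,(2|z_0|/\delta)^d.$$
By (6), the sum over $h$ and $d$ converges when $|z_0|$ is below a bound independent of $k$.

On the region where $1/3<|U_0|<3$ and the other $U_i$ are small, the polynomials (1) have simple roots. There $y\mapsto(U,u)$ is a locally invertible holomorphic Miura transformation. Hence the $\epsilon$-coefficients of $R(U,Q)$ are holomorphic on this region for small $Q$.

**Step 3: equation (2).** Work in the Banach algebra of bounded holomorphic functions on $1/2<|\lambda|<2$, where $[\ ]_-$ is a bounded operator. At $\epsilon=0$, the implicit function theorem solves (2) holomorphically for small $(v,Q)$. At each higher order in $\epsilon$, (2) is a linear equation with the same invertible linearization.

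The Taylor coefficients in $Q$ of this solution are rational in $\lambda$, with finite poles only at $v_0$. Their expansions on the annulus and at infinity agree, so this is the formal solution. ∎

## 5. Genus zero

In this section $\epsilon=0$, so $P(\lambda)$ is of hydrodynamic type with metric $g-\lambda\eta$. We use the following theorem, with the arm indices reversed relative to the source.

**Theorem (Shiraishi [25]).** *For $n\ge3$, the quantum cohomology of $\mathbb P^1_a$ is the unique Frobenius manifold of charge one with flat coordinates $t^i$ $(i\in I)$, $t^*=u$, and potential $F$ such that:*

1. *the unit is $\partial_0$, and the Euler field is $E=\sum d_it^i\partial_i+\chi\partial_u$;*
2. *the nonzero pairings are $\eta(\partial_0,\partial_u)=1$ and $\eta(\partial_{s,j},\partial_{s,a_s-j})=1/a_s$;*
3. *$F|_{t^0=0}$ is a power series of weight $2$ in the $t^{s,j}$ and $Q=e^u$;*
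4. *$F|_{t^0=Q=0}$ is a sum of polynomials, each involving one arm;*
5. *the algebra at $t^i=Q=0$ is $\mathbb C[x_1,\dots,x_n]/(x_sx_{s'},\,a_sx_s^{a_s}-a_{s'}x_{s'}^{a_{s'}})_{s\ne s'}$, with $\partial_{s,j}=x_s^{a_s-j}$ and $\partial_u=a_sx_s^{a_s}$;*
6. *$Q\prod_st^{s,a_s-1}$ has coefficient $1$ in $F$.*

### 5.1. Flat coordinates

Fix an arm, write $a=a_s$, and put $\ell_k=\log\Lambda_k$. The constant metric $C(1)^{-1}$ is given by
$$(\ell_k,\ell_l)=\tfrac1a-\delta_{kl},\qquad(\ell_k,u)=\tfrac1a,\qquad(u,u)=\chi,\tag{9}$$
and different arms are orthogonal.

Since $\eta$ is independent of $Q$, we may compute it at $Q=0$. There the $-\Lambda_k$ are the roots of $\varphi_s(p)=\lambda$, where
$$\varphi_s(p)=p^a+v_{s,1}p^{a-1}+\dots+v_{s,a-1}\,p+v_0.$$
Expand the root $p\sim\zeta$ as $\log p=\log\zeta-\frac1a\sum_{j\ge1}\tau_j\zeta^{-j}$. Then $\tau_a=v_0$. For $j<a$, $\tau_j$ equals $v_{s,j}$ plus a polynomial without linear terms in the earlier $v_{s,k}$.

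For $0<j<a$ the sums $\psi_j=-\sum_k\omega^{j(k-1)}\ell_k$ equal $\text{const}+\zeta^{-j}(\tau_j+O(\lambda^{-1}))$. By (9), $(\psi_j,\psi_l)=-a\,\delta_{j+l,a}$. The leading term in $\lambda$ gives $\eta(d\tau_j,d\tau_l)=a\,\delta_{j+l,a}$.

Thus $t^{s,j}=\tau_j$, $t^0=v_0$ and $t^*=u$ are flat coordinates satisfying condition 2. The formula for $P_2$, together with (9) and $[\mathbf e,w]=0$, gives
$$g(du,\cdot)=E,\qquad g^{00}=2\partial_uw_0.\tag{10}$$

### 5.2. The Frobenius structure

Write $P_2^{\alpha\beta}=g^{\alpha\beta}\partial_x+\Gamma^{\alpha\beta}_\gamma t^\gamma_x$. The connection of $g-\lambda\eta$ is torsion-free and flat for every $\lambda$. This means that the forms $\Gamma^{\alpha\beta}=\Gamma^{\alpha\beta}_\gamma dt^\gamma$ are closed and that
$$\eta^{\alpha\gamma}\Gamma^{\beta\delta}_\gamma=\eta^{\beta\gamma}\Gamma^{\alpha\delta}_\gamma,\qquad g^{\alpha\gamma}\Gamma^{\beta\delta}_\gamma=g^{\beta\gamma}\Gamma^{\alpha\delta}_\gamma,\qquad\Gamma^{\alpha\beta}_\nu\Gamma^{\nu\gamma}_\delta=\Gamma^{\alpha\gamma}_\nu\Gamma^{\nu\beta}_\delta.\tag{11}$$

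Since $\int u\,dx$ is a Casimir of $P(\lambda)$, we have $\Gamma^{\alpha*}=0$. Hence $\Gamma^{*\beta}=dg^{*\beta}=d_\beta\,dt^\beta$. The middle identity of (11) with $\alpha=*$ now gives $\iota_E\Gamma^{\beta\delta}=d_\delta\,g^{\beta\delta}$. By homogeneity and Cartan's formula,
$$(d_\beta+d_\delta)\,\Gamma^{\beta\delta}=d_\delta\,dg^{\beta\delta}.$$

Put $c^{\beta\delta}_\gamma=\partial_\gamma g^{\beta\delta}/(d_\beta+d_\delta)$, except that $c^{**}_\gamma=\delta^*_\gamma$. Then $\Gamma^{\beta\delta}_\gamma=d_\delta\,c^{\beta\delta}_\gamma$ and $c^{*\beta}_\gamma=\delta^\beta_\gamma$. So $c$ is a commutative product on one-forms with unit $du$.

We have $d_\delta\neq0$ for $\delta\ne*$. The first and third identities of (11) therefore make the product $\eta$-invariant and associative. The forms $c^{\beta\delta}_\gamma dt^\gamma$ are closed, so there is a potential $F$. We obtain a Frobenius manifold with unit $\mathbf e$, Euler field $E$ and intersection form $g$. This gives condition 1.

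### 5.3. The remaining conditions

At $Q=0$ we have $g^{0i}=0$ for $i\in I$, and distinct arms are $g$-orthogonal. So the derivatives $\partial_u\partial_\alpha\partial_\beta F$ with $\alpha,\beta\ne0$ vanish at $Q=0$, as do the third derivatives that mix two arms. With homogeneity, this lets us choose $F$ satisfying conditions 3 and 4.

For condition 5, set $Q=\lambda=0$ and use the power sums $\pi_j=\sum_k\Lambda_k^j$. By (9),
$$g(d\pi_j,d\pi_l)=jl\,(\pi_j\pi_l/a-\pi_{j+l}).$$
Modulo terms of degree at least two in $v$, Newton's identities give $\pi_j\equiv(-1)^{j-1}j\tau_j$, and both sides vanish for $j>a$. Hence $g(d\tau_j,d\tau_l)\equiv(j+l)\tau_{j+l}$. At the origin, therefore, $d\tau_j\cdot d\tau_l$ equals $a\,d\tau_{j+l}$ for $j+l\le a$ and vanishes otherwise. This is condition 5, with $d\tau_j$ corresponding to $a\,x_s^j$.

Finally, (10) gives $\partial_u^2F=g^{00}/2=\partial_uw_0$. By (2) and (5), $w_0=Q\prod_sv_{s,a_s-1}+O(Q^2)$, which gives condition 6. With Proposition 3, this proves Theorem B(1). ∎

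## 6. Central invariants

The *symbol* of an operator is obtained by setting all $x$-derivatives of the fields to zero, and putting $\epsilon=1$ and $\partial_x=\kappa$. Symbols multiply. Put
$$\mathcal D(\lambda,\kappa)=\det\big(\kappa^{-1}\operatorname{symb}P(\lambda)\big).$$
This is a polynomial of degree $|I|+1$ in $\lambda$.

If the roots $\lambda_k$ of $\mathcal D(\lambda,0)$ are simple, they are canonical coordinates. Put $\eta_k=\eta(d\lambda_k,d\lambda_k)$. By second-order perturbation theory, the formula for the central invariants $c_k$ in [7, §2] says that the roots of $\mathcal D(\lambda,\kappa)$ are
$$\lambda_k+3c_k\eta_k\kappa^2+O(\kappa^3).\tag{12}$$
We compute these roots as series in $Q^{1/2}$.

Choose a small generic $v^\circ$, so that the polynomials $\varphi_s$ are Morse and all their critical values are distinct and different from $v_0^\circ$. Consider two cases:

* $\lambda^\circ$ is a critical value of $\varphi_s$. Put $i=(s,1)$, and order the roots on this arm so that $\Lambda_1=\Lambda_2$.
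* $\lambda^\circ=v_0^\circ$. Put $i=0$, and order the roots on each arm so that $\Lambda_{a_s}=0$.

Since $T\in\mathcal K_i$, it is a power series in $Q$ with coefficients regular in $\xi=(X_i,(Y_j)_{j\ne i})$. At $Q=\epsilon=0$, the map $\xi\mapsto U$ is a local biholomorphism at the chosen point over $v^\circ-\lambda^\circ\mathbf e$. Indeed, the coordinates $\xi$ describe a factorization of each arm polynomial into coprime factors. In the first case one factor is quadratic, with coefficients $X_i=\Lambda_1+\Lambda_2$ and $Y_{s,2}=\Lambda_1\Lambda_2$.

We can therefore solve $T(\xi,Q)=T(\lambda)$ for $\xi$ as a series in $Q$, with coefficients holomorphic near $(v^\circ,\lambda^\circ)$. By (7), we may compute $\mathcal D$ in the coordinates $(\xi,u)$, up to a unit.

The Fréchet derivative of $(\xi,u)$ in $y$ is triangular. The diagonal entries of its symbol are units, except for $Y_i-M_iY_i^{-1}e^\kappa$. So, up to units,
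$$\mathcal D\sim\big(Y_i-M_iY_i^{-1}e^{\kappa}\big)\big(Y_i-M_iY_i^{-1}e^{-\kappa}\big)=X_i^2-4M_i\cosh^2(\kappa/2).\tag{13}$$

In the first case, (13) equals $(\Lambda_1-\Lambda_2)^2$ at $Q=\kappa=0$, and this has a simple zero at $\lambda^\circ$. In the second case, $X_0=v_0-\lambda+O(Q)$ and $M_0/Q$ is a unit. There are then two roots
$$v_0\pm2\cosh(\kappa/2)\Big(Q\prod_sv_{s,a_s-1}\Big)^{1/2}+O(Q).$$
We have found $\sum(a_s-1)+2=|I|+1$ distinct roots. This proves generic semisimplicity.

Each root solves $\sigma=2\cosh(\kappa/2)$, where $\sigma=X_i/\sqrt{M_i}=z_i^{1/2}+z_i^{-1/2}$ for a suitable branch. At the root, $\sigma_\lambda=\partial\sigma/\partial\lambda\ne0$. Thus the root is
$$\lambda_k+\frac{\kappa^2}{4\sigma_\lambda}+O(\kappa^4).$$

Since $(\log z_i,\log z_i)=C_{ii}(1)=-2$, we have
$$(g-\lambda\eta)(d\sigma,d\sigma)=2-\sigma^2/2.$$
Differentiate in $\lambda$ and put $\lambda=\lambda_k$. There $\sigma=2$, and $d\sigma=-\sigma_\lambda\,d\lambda_k$ lies in the kernel of $g-\lambda_k\eta$. We obtain $\sigma_\lambda^2\eta_k=2\sigma_\lambda$, so $1/(4\sigma_\lambda)=\eta_k/8$.

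Comparison with (12) gives $c_k=1/24$. By Proposition 3, this identity of series is an identity of analytic functions. This proves Theorem B(2). ∎

## 7. All genera

We use three known results. They apply because the quantum cohomology is now known to be convergent and generically semisimple.

**(K1)** The functions (4) satisfy commuting evolution equations $\hat D_{\alpha,p}$, whose $\epsilon^k$ terms are differential polynomials of degree $k+1$ [1]. By the divisor equation, their coefficients lie in $\mathbb C[[t^i,Q]][u]$. By the Givental–Teleman theorem [15, 26], these are the DZ flows of the Frobenius manifold [10]. In particular, the series are expansions of meromorphic functions on the polydisc where $F$ converges.

These flows preserve a Poisson pencil $(\hat P_1,\hat P_2)$ whose central invariants are $1/24$ [17]. This pencil is obtained from the flat pencil by a quasi-Miura transformation [10]. That transformation is meromorphic in $(t^i,Q)$ and commutes with $\mathbf e$. Since the charge is one, it also commutes with $E$.

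**(K2)** Two holomorphic semisimple Poisson pencils with the same leading term and the same central invariants are related, on a small ball, by a Miura transformation with identity leading term [6, 7].

**(K3)** Call $Z=\sum_{k\ge0}\epsilon^kZ_k$, with $\deg Z_k=k+1$, *bihamiltonian* if it preserves $\hat P_1$ and $\hat P_2$. On a small ball such vector fields commute. The map $Z\mapsto Z_0$ is a bijection onto the flows $\eta\,\partial_x\nabla h$ with
$$\partial_\alpha\partial_\beta h=c^\gamma_{\alpha\beta}\,\partial_\gamma\partial_0h.\tag{14}$$
See [6, 8].

By Theorem B(1), B(2) and (K2), there is a Miura transformation $\mu$ on a small ball that carries $(P_1,P_2)$ to $(\hat P_1,\hat P_2)$. In flat coordinates its leading term is the identity. We must match the flows and extend $\mu$ to the large radius limit.

**Step 1: the flows.** The leading term of $\hat D_{\alpha,p}$ is $\eta\,\partial_x\nabla\theta_{\alpha,p+1}$. Here $\theta_{\alpha,0}=\eta_{\alpha\beta}t^\beta$ and $\partial_0\theta_{\alpha,p+1}=\theta_{\alpha,p}$. At $\epsilon=0$ these densities satisfy [10]
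$$P_2\,\delta\theta_{\alpha,p}=(p+1-d_\alpha)\,P_1\delta\theta_{\alpha,p+1}+\chi\,\delta_{\alpha0}\,P_1\delta\theta_{*,p}.$$

Modulo constant densities, the leading terms of $\int u\,dx$ and of the $h_{\bullet,m}$ with $m\le1$ span the same space as the $\int\theta_{\alpha,0}$ and $\int\theta_{0,1}$. This follows from §3 and §5.1. The factor $p+1-d_\alpha$ vanishes only for $(\alpha,p)=(0,0)$. Induction using Theorem A therefore shows that the leading terms of our flows and of the DZ flows span the same space.

Let $D_{\alpha,p}$ be a combination of our flows with the same leading term as $\hat D_{\alpha,p}$. By (K3), $\mu_*D_{\alpha,p}=\hat D_{\alpha,p}$, and the $D_{\alpha,p}$ form a basis of the span of our flows.

**Step 2: making $\mu$ commute with $\mathbf e$.** For both pencils, $\mathcal L_{\mathbf e}$ sends the second operator to the first and the first to zero. So $\mu_*\mathbf e-\mathbf e=\epsilon Z$ with $Z$ bihamiltonian. Let $h$ be the density of $Z_0$.

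The system $\partial_\alpha\partial_\beta\tilde h=c^\gamma_{\alpha\beta}\partial_\gamma h$ is compatible, by (14) and associativity. A solution has $\partial_0\tilde h=h+\text{const}$, so it also satisfies (14). The corresponding bihamiltonian field $\tilde Z$ satisfies $[\mathbf e,\tilde Z]=Z$, by (K3). After composing $\mu$ with $\exp(\pm\epsilon\tilde Z)$, with the appropriate sign, we may assume that $\mu_*\mathbf e=\mathbf e$.

The remaining freedom is composition with $\exp(\epsilon Z)$, where $Z$ is bihamiltonian and $[\mathbf e,Z]=0$. By (14), these $Z$ are exactly the linear combinations of the $\hat D_{\alpha,0}$.

**Step 3: the initial data.** Let $\Sigma$ be the set of jets with $t_x=\mathbf e$ and all higher derivatives zero. On $\Sigma$ we have $\partial_x=\mathbf e$, so $\mu$ preserves $\Sigma$. By the string equation, $\hat D_{\alpha,0}$ restricts to $\partial_\alpha$ on $\Sigma$.

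The same is true of $D_{\alpha,0}$. This is clear for $D_{0,0}=\partial_x$. Each other primary flow is a multiple of $P_1\delta h_{\bullet,m+1}$, with $(\bullet,m)=(0,1)$ or $(s,j/a_s)$, $j<a_s$. Here $h_{\bullet,m}$ is $-\int v_0\,dx$ or depends only on the $v_{s,k}$. So on $\Sigma$ its gradient is constant in $x$ and independent of $\epsilon$. Since $\mathbf e(h_{\bullet,m+1})=mh_{\bullet,m}$, along $\Sigma$ we have
$$\delta h_{\bullet,m+1}=mx\,\delta h_{\bullet,m}+\text{const}.$$
Along $\Sigma$, $P_1$ is a constant coefficient operator $\eta\,\partial_x+O(\partial_x^2)$. The flow therefore has no $\epsilon$-corrections on $\Sigma$, as claimed.

It follows that $\mu|_\Sigma$ is translation by a constant vector $\sum_{k\ge1}\epsilon^kb_k$. Use the remaining freedom to make $b_1=0$. Then $\mu$ is unique.

The two pencils have the same homogeneity, so uniqueness shows that $\mu$ commutes with $E$. The constant $b_k^\alpha$ is the coefficient of $\epsilon^k(t^0_x)^k$ in $\mu^\alpha$, so it has weight $d_\alpha-k$. This weight is nonzero for $k\ge2$, and so $b_k=0$. Hence **$\mu$ is the identity on $\Sigma$**.

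**Step 4: extension to $Q=0$.** Let $\mathcal S$ be the ring of polynomials in $u$ whose coefficients are meromorphic on the polydisc and lie in $\mathbb C[[t^i,Q]]$. It is closed under differentiation and contains the coefficients of both hierarchies. By Steps 1 and 3,
$$D_{\alpha_1,p_1}\cdots D_{\alpha_r,p_r}\,\mu^\beta\big|_\Sigma=\hat D_{\alpha_1,p_1}\cdots\hat D_{\alpha_r,p_r}\,\hat t^\beta\big|_\Sigma.\tag{15}$$

At $\epsilon=0$ and on $\Sigma$ we have $D_{\alpha,p}(\partial_x^kt^\beta)=\eta^{\beta\gamma}\partial_\gamma\theta_{\alpha,p-k}$. This equals $\delta^\beta_\alpha$ for $k=p$ and vanishes for $k>p$. So along $\Sigma$ the flows form a unitriangular frame of the jet space, with entries in $\mathcal S$.

Now induct on the power of $\epsilon$, then on $r$, then on $\sum p_j$. Equation (15) determines every partial derivative of $\mu$ along $\Sigma$ and shows that it lies in $\mathcal S$. Each term of $\mu$ is polynomial in the $x$-derivatives of the fields, so all coefficients of $\mu$ lie in $\mathcal S$.

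In particular, $\mu$ continues analytically along $u\mapsto u+2\pi i$. Both pencils are invariant under this shift, so by uniqueness $\mu$ is too. Its coefficients are therefore independent of $u$ and lie in $\mathbb C[[t^i,Q]]$. By homogeneity they lie in $\mathbb C[t^i][[Q]]=\mathbb C[v][[Q]]$.

Thus $\mu$ intertwines the two hierarchies over the Novikov ring. It fixes $\Sigma$, so it sends the initial data $v=x\mathbf e$, $u=0$ to $\hat t=x\mathbf e$. By the string equation, these are the initial data of (4). This proves Theorem B(3). ∎

## References

1. A. Buryak, H. Posthuma, S. Shadrin, *A polynomial bracket for the Dubrovin–Zhang hierarchies*, J. Differential Geom. 92 (2012).
2. G. Carlet, *The extended bigraded Toda hierarchy*, arXiv:math-ph/0604024.
3. G. Carlet, J. van de Leur, *Hirota equations for the extended bigraded Toda hierarchy and the total descendent potential of $\mathbb{CP}^1$ orbifolds*, arXiv:1304.1632.
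4. J. Cheng, T. Milanov, *The extended D-Toda hierarchy*, arXiv:1909.12735; *Hirota quadratic equations for the Gromov–Witten invariants of $\mathbb P^1_{n-2,2,2}$*, arXiv:1910.03150.
5. B. Dubrovin, *Flat pencils of metrics and Frobenius manifolds*, in Integrable Systems and Algebraic Geometry (Kobe/Kyoto, 1997), 47–72.
6. B. Dubrovin, S.-Q. Liu, Y. Zhang, *On Hamiltonian perturbations of hyperbolic systems of conservation laws I*, Comm. Pure Appl. Math. 59 (2006).
7. B. Dubrovin, S.-Q. Liu, Y. Zhang, *Frobenius manifolds and central invariants for the Drinfeld–Sokolov bihamiltonian structures*, arXiv:0710.3115.
8. B. Dubrovin, S.-Q. Liu, Y. Zhang, *Bihamiltonian cohomologies and integrable hierarchies II: the tau structures*, arXiv:1701.03222.
9. B. Dubrovin, Y. Zhang, *Extended affine Weyl groups and Frobenius manifolds*, Compositio Math. 111 (1998).
10. B. Dubrovin, Y. Zhang, *Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov–Witten invariants*, arXiv:math/0108160.
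11. B. Dubrovin, Y. Zhang, *Virasoro symmetries of the extended Toda hierarchy*, Comm. Math. Phys. 250 (2004).
12. E. Frenkel, E. Mukhin, *Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras*, Comm. Math. Phys. 216 (2001).
13. E. Frenkel, N. Reshetikhin, *The $q$-characters of representations of quantum affine algebras and deformations of W-algebras*, Contemp. Math. 248 (1999).
14. E. Getzler, *The Toda conjecture*, in Symplectic Geometry and Mirror Symmetry (Seoul, 2000), 51–79.
15. A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
16. D. Hernandez, *The $t$-analogs of $q$-characters at roots of unity for quantum affine algebras and beyond*, arXiv:math/0305366.
17. S.-Q. Liu, Z. Wang, Y. Zhang, *Linearization of Virasoro symmetries associated with semisimple Frobenius manifolds*, arXiv:2109.01846.
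18. I. Marshall, *Poisson reduction of the space of polygons*, arXiv preprint (2010).
19. T. Milanov, *Elliptic orbifold lines and integrable hierarchies*, arXiv:2606.08909.
20. T. Milanov, Y. Shen, H.-H. Tseng, *Gromov–Witten theory of Fano orbifold curves, Gamma integral structures and ADE-Toda hierarchies*, Geom. Topol. 20 (2016).
21. T. Milanov, H.-H. Tseng, *The spaces of Laurent polynomials, $\mathbb P^1$-orbifolds, and integrable hierarchies*, arXiv:math/0607012.
22. N. Nekrasov, V. Pestun, S. Shatashvili, *Quantum geometry and quiver gauge theories*, Comm. Math. Phys. 357 (2018).
23. A. Okounkov, R. Pandharipande, *The equivariant Gromov–Witten theory of $\mathbb P^1$*, Ann. of Math. 163 (2006).
24. P. Rossi, *Gromov–Witten theory of orbicurves, the space of tri-polynomials and symplectic field theory of Seifert fibrations*, arXiv:0808.2626.
25. Y. Shiraishi, *On Frobenius manifolds from Gromov–Witten theory of orbifold projective lines with $r$ orbifold points*, arXiv:1412.3575.
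26. C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
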